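\documentclass{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\co}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\coker}{\operatorname{coker}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{Number fields with prescribed cyclotomic $\lambda$-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be a prime number and $r\geq 0$ an integer. We prove that there are infinitely many number fields whose cyclotomic $\Z_p$-extension has Iwasawa invariants $\mu=0$ and $\lambda=r$. No hypothesis on $p$ is needed. For $p$ odd and $r\geq 1$, the fields are non-Galois extensions of degree $p$ of a totally real field, and their Iwasawa modules are generated by the primes above $p$. The proof rests on Poitou--Tate duality, Nakayama's lemma, and a stability result for Selmer groups in towers of cyclic extensions of degree $p$.
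\end{abstract}

\section{Introduction}
Let $p$ be a prime number and $K$ a number field. Let $K_\infty=\bigcup_n K_n$ be the cyclotomic $\Z_p$-extension of $K$, and $X_K$ the Galois group of the maximal unramified abelian pro-$p$-extension of $K_\infty$. Iwasawa \cite{Iwa59} proved that for large $n$ the exponent of $p$ in the class number of $K_n$ is
\[ \lambda_p(K)\,n+\mu_p(K)\,p^n+\nu_p(K).\]
Here $\lambda_p(K)$ is the $\Z_p$-rank of $X_K$. The invariant $\mu_p(K)$ is conjectured to vanish, and it does for $K$ abelian \cite{FW79}. The invariant $\lambda_p(K)$ is the analogue of twice the genus of a curve. This paper answers the following question: for a given $p$, which integers occur as $\lambda_p(K)$?

We recall what is known.
\begin{enumerate}
\item[(i)] (\cite{Fer80}, \cite{Kid79}) For $p=2$ there is an explicit formula for $\lambda_2$ of imaginary quadratic fields, and it takes every value.
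\item[(ii)] (\cite{Hor87}, \cite{Joc94}, \cite{San93}) For $p$ odd, each of the conditions $\lambda_p=0$, $\lambda_p=1$ and $\lambda_p\geq 2$ holds for infinitely many imaginary quadratic fields. The heuristics of \cite{EJV11} predict that every value occurs.
\item[(iii)] (\cite{Kid80}, \cite{Iwa81}) Formulas of Riemann--Hurwitz type describe the growth of $\lambda_p$ in Galois $p$-extensions when $\mu_p=0$. They show that $\lambda_p$ does not change modulo $p-1$ in such extensions.
\item[(iv)] (\cite{Oza04}, \cite{FOO06}) Ozaki constructed $\Z_p$-extensions with a prescribed finite Iwasawa module, and $\Z_p$-extensions with a prescribed $\mu$-invariant. Fujii, Ohgi and Ozaki took up the problem of prescribing $\lambda$ and solved it for the small primes $p\leq 5$.
\end{enumerate}
If one allows ramification at a suitable finite set of primes different from $p$, then every rank already occurs over $\Q_\infty$, see \cite[Remark 1.1]{IMO13}. For $X_K$ itself and general $p$, the question has to our knowledge remained open. By (iii), Galois $p$-extensions of the fields in (ii) with known $\lambda_p$ only reach the classes of $0$ and $1$ modulo $p-1$.

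Our main result is
\begin{thm}\label{thm:main}
For every prime number $p$ and every integer $r\geq 0$, there are infinitely many number fields $K$ such that $\mu_p(K)=0$ and $\lambda_p(K)=r$.
\end{thm}

For $p$ odd we obtain more precise information.
\begin{thm}\label{thm:odd}
Let $p$ be an odd prime and $r\geq 1$. There is a totally real field $k$ of $p$-power degree which has infinitely many extensions $K$ of degree $p$ with the following properties.

$(1)$ $p$ is unramified in $K$, and $X_K$ is generated over $\Z_p$ by the Frobenius elements of the primes above $p$. In particular $\Gal(K_\infty/K)$ acts trivially on $X_K$, and the $p$-class group of every $K_n$ is generated by the primes above $p$.

$(2)$ $X_K$ is the direct sum of $\Z_p^r$ and a finite group.
\end{thm}

\begin{rmk}
$(1)$ The prime $p$ may be irregular, and the proof uses neither $p$-adic $L$-functions nor any unproved conjecture.

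$(2)$ The fields in Theorem~\ref{thm:odd} are not CM fields, and we control neither their degree nor $\nu_p(K)$. The prediction of \cite{EJV11} for imaginary quadratic fields is not addressed here.
\end{rmk}

The Galois closure of $K/k$ will have group $\F_p\rtimes\F_p^\times$. We arrange that the number of primes above $p$ grows from $k$ to $K$ by exactly $r$ more than the unit rank does. This forces $\lambda_p(K)\geq r$ and avoids the congruence in (iii). The difficulty is the upper bound. It involves the class group of the cyclic resolvent field of $K/k$, about which we know nothing, not even that its $\mu$-invariant vanishes. However, $K$ does not contain the resolvent field. We first enlarge $k$ until the unknown groups are small compared with $[k:\Q]$. We then choose the ramified primes of $K/k$ so that these groups do not contribute to $\lambda_p(K)$.

Several of our tools come from earlier work. That the first step of a filtration controls class groups along a $p$-tower is the principle behind the stability theorems of Fukuda \cite{Fuk94} and Li--Ouyang--Xu--Zhang \cite[\S3]{LOXZ22}. The latter paper also uses Nakayama's lemma to show that class groups in a tower are generated by the wildly ramified primes. Filtering the class group of a non-Galois field of degree $p$ by powers of a character goes back to \cite{CE05} and \cite{SS19}. Lowering Selmer ranks by auxiliary primes is due to Mazur and Rubin \cite{MR10}. The obstruction in Proposition~\ref{prop:lift} is a Cassels--Tate pairing in the sense of \cite{MS21}, and we govern it by a Frobenius element as in \cite{Smi16}. The existence part of that proposition is a form of the Gras--Munnier theorem \cite{GM98}. Apart from standard class field theory and duality, everything we need for odd $p$ is proved below.

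In \S2 we fix notation and collect some lemmas. In \S3 we prove the lifting result and use it to construct $k$. The field $K$ is constructed in \S4, where Theorem~\ref{thm:odd} is proved. The short \S5 treats $p=2$.

\section{Preliminary}

\subsection{Notations and Conventions}
Until \S5 the prime $p$ is odd. For a number field $k$, let $G_k$ be its absolute Galois group and $P=P_k$ the set of its primes above $p$. For a place $v$, let $G_v\subset G_k$ be a decomposition group; a subscript $v$ denotes restriction to $G_v$. If $S$ is a finite set of places containing $P$ and the infinite places, then $G_S$ is the Galois group of the maximal extension of $k$ unramified outside $S$, and $H^1_S(M)=H^1(G_S,M)\subset H^1(k,M)$. We write $S+q$ for $S\cup\{q\}$. Since $p$ is odd, $H^1$ and $H^2$ vanish at the infinite places for all our modules.

A \emph{character} is a continuous homomorphism $\psi:G_k\to\F_p^\times$. We also write $\psi$ for the group $\F_p$ with $G_k$ acting through $\psi$, so that $1$ is the trivial module. Let $\omega$ be the mod $p$ cyclotomic character and $\psi^*=\omega\psi^{-1}$. We identify $\omega$ with $\mu_p$ and let $\inv_v:H^2(k_v,\omega)\to\F_p$ be the local invariant.

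Fix a surjection $\kappa:G_\Q\to\Z_p$ cutting out $\Q_\infty$. For $v$ finite, let $u_v:G_v\to\Z_p$ be the unramified homomorphism with $u_v(\Frob_v)=1$. The same letters denote their restrictions and their reductions modulo $p$. If $p$ is unramified in $k$, then $\kappa \bmod p$ is ramified at each $v\in P$, so $\kappa$ and $u_v$ are independent modulo $p$. A totally real field $k$ is called \emph{$p$-rational} if it has only one cyclic extension of degree $p$ unramified outside $p$.

\subsection{Selmer groups}
Let $\psi$ be a character unramified outside $S$. A family $L$ of subspaces $L_v\subset H^1(k_v,\psi)$, $v\in S$, defines the Selmer group $\Sel_L=\{c\in H^1_S(\psi): c_v\in L_v \text{ for } v\in S\}$. The annihilators $L_v^\perp$ under local Tate duality define the dual Selmer group $\Sel_{L^\perp}\subset H^1_S(\psi^*)$. We use the following standard facts, see \cite[Chapters VII--IX]{NSW08} and \cite[\S2.3]{MR04}. Write $h^0$ for $\dim H^0$.

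\begin{prop}\label{prop:PT}
$(1)$ One has
\[\dim\Sel_L-\dim\Sel_{L^\perp}=h^0(k,\psi)-h^0(k,\psi^*)+\sum_{v\in S}\bigl(\dim L_v-h^0(k_v,\psi)\bigr).\]

$(2)$ If $L\subset L'$, the image of $\Sel_{L'}$ in $\bigoplus_v L'_v/L_v$ is the annihilator of $\Sel_{L^\perp}$ under the sum of the local pairings.

$(3)$ The map $H^2(k,\psi)\to\prod_v H^2(k_v,\psi)$ is injective, and $\sum_v\inv_v=0$ on $H^2(k,\omega)$.

$(4)$ If $v\nmid p$ is finite and $\psi$ is unramified at $v$, then $H^1(k_v,\psi)/H^1_\ur(k_v,\psi)$ is dual to $H^1_\ur(k_v,\psi^*)$. It has dimension $1$ if $\psi_v=\omega_v$, and is zero otherwise.
\end{prop}

Now assume that $p$ is unramified in $k$, and let $\Sigma\subset P$. For $v$ finite, define $U_v^\Sigma\subset\Hom(G_v,\F_p)$ by
\[U^\Sigma_v=\begin{cases}\F_p\kappa+\F_pu_v & \text{if } v\in\Sigma,\\ \F_p\kappa&\text{if } v\in P\setminus\Sigma,\\ \F_pu_v&\text{if } v\nmid p.\end{cases}\]
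For a finite $\F_p[G_v]$-module $M$, let $L^\Sigma_v(M)\subset H^1(k_v,M)$ be spanned by the cocycles $g\mapsto x(g)m$ with $x\in U_v^\Sigma$ and $m\in M^{G_v}$. This subspace is functorial in $M$. For $v$ infinite put $L_v^\Sigma(M)=0$. For a finite $v\nmid p$ we have $L_v^\Sigma(\psi)=H^1_\ur(k_v,\psi)$.

Denote by $A^\Sigma(k,\psi)$ and $B^\Sigma(k,\psi)$ the Selmer group and the dual Selmer group of the family $L^\Sigma_v(\psi)$. They do not depend on $S$. If $\psi\neq\omega$, then Proposition~\ref{prop:PT}(1) reads
\begin{equation}\label{eq:GW}
\dim A^\Sigma(k,\psi)-\dim B^\Sigma(k,\psi)=h^0(k,\psi)+\#\{v\in\Sigma:\psi_v=1\}-\#\{v\mid\infty:\psi_v=1\}.
\end{equation}

\subsection{Extensions of degree $p$}\label{sec:degp}
Let $\chi$ be a character and $\theta$ a $1$-cocycle with values in $\chi$. For a character $\psi$, let $W(\theta,\psi)$ be $\F_p^2$ with the action
\[g(c,e)=\psi(g)\bigl(c,\ \chi(g)e+\theta(g)c\bigr).\]
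There is an exact sequence $0\to\chi\psi\to W(\theta,\psi)\to\psi\to0$. A pair of cochains $(c,e)$ is a cocycle of $W(\theta,\psi)$ if and only if $dc=0$ and $de=-\theta\cup c$. If $\theta=\theta'+da$ with $a\in\F_p$, then $(c,e)\mapsto(c,e+ac)$ is an isomorphism $W(\theta,\psi)\to W(\theta',\psi)$. The same definitions apply to $G_v$.

Suppose that $\theta$ is not a coboundary. Then $g\cdot z=\chi(g)z+\theta(g)$ is a transitive action of $G_k$ on the set $\F_p$. The stabilizer of $0$ defines an extension $k_\theta/k$ of degree $p$, which is cyclic if $\chi=1$. Let $V$ be the space of functions $\F_p\to\F_p$, with $(gf)(z)=f(g^{-1}\cdot z)$. By Shapiro's lemma,
\[H^1(k_\theta,\psi)=H^1(k,V\otimes\psi).\]
For $0\leq i\leq p-1$ let $V_i\subset V$ consist of the polynomials of degree at most $i$, and put $V_{-1}=0$. We have $gz^i=\chi(g)^{-i}(z^i-i\theta(g)z^{i-1}+\cdots)$. Using the basis $z^i,-iz^{i-1}$ for the second isomorphism, we get
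\begin{equation}\label{eq:graded}
(V_i/V_{i-1})\otimes\psi\cong\chi^{-i}\psi\quad(i\geq0),\qquad (V_i/V_{i-2})\otimes\psi\cong W(\theta,\chi^{-i}\psi)\quad(i\geq1).
\end{equation}
For a cocycle $x$ with values in $V_i\otimes\psi$, we call its image in $H^1(k,\chi^{-i}\psi)$ the \emph{leading class} of $x$. If it is zero, then $x$ is cohomologous to a cocycle with values in $V_{i-1}\otimes\psi$.

\begin{lem}\label{lem:local}
Suppose $p$ is unramified in $K=k_\theta$. Let $\Sigma\subset P_k$ and let $\Sigma_K$ be the set of primes of $K$ above $\Sigma$. Let $x$ be a cocycle with values in $V_i\otimes\psi$ which represents an element of $A^{\Sigma_K}(K,\psi)$. Let $v$ be a finite place of $k$ such that either
\begin{enumerate}
\item[(a)] $\theta|_{G_v}$ is a coboundary, or
\item[(b)] $\chi_v=1$ and $\psi_v\neq1$.
\end{enumerate}
Then for every quotient $M$ of $V_i\otimes\psi$, the image of $x$ in $H^1(k_v,M)$ lies in $L^\Sigma_v(M)$.
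\end{lem}
\begin{proof}
By functoriality we may take $M=V_i\otimes\psi$. In case (a), $G_v$ fixes a point of $\F_p$, so it acts on $V$ through a group of order prime to $p$. For $w\mid v$ the degree $[K_w:k_v]$ is prime to $p$, hence $U_w^{\Sigma_K}$ is the restriction of $U_v^\Sigma$. Thus Shapiro's isomorphism identifies $\bigoplus_{w\mid v}L_w^{\Sigma_K}(\psi)$ with $L_v^\Sigma(V\otimes\psi)$. Now apply a $G_v$-equivariant projection of $V$ onto $V_i$.

In case (b), $[K_w:k_v]$ is $1$ or $p$, so $\psi_w\neq1$ and $x$ is trivial in $H^1(k_v,V\otimes\psi)$. All composition factors of the $G_v$-module $V\otimes\psi$ are isomorphic to $\psi_v$. Hence $H^0(k_v,(V/V_i)\otimes\psi)=0$, and $x$ is already trivial in $H^1(k_v,V_i\otimes\psi)$.
\end{proof}

\subsection{Three auxiliary lemmas}
Assume that $p$ is unramified in $k$, and let $\eta$ be a character unramified at $p$. Let $\Psi$ be the group generated by $\eta$, and let $F$ be the fixed field of $\ker\eta\cap\ker\omega$. Since $k(\mu_p)/k$ is totally ramified of degree $p-1$ above $p$, we have $\Gal(F/k)=\eta(G_k)\times\F_p^\times$, and $\Psi$ and $\Psi\omega$ are disjoint. For $\psi\in\Psi\cup\Psi\omega$, a class in $H^1(k,\psi)$ restricts to a well-defined homomorphism $G_F\to\F_p$.

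\begin{lem}\label{lem:indep}
Let $\eta$ be unramified outside $S$. Then the evaluation map
\[G_F\longrightarrow\bigoplus_{\psi\in\Psi\cup\Psi\omega}\Hom\bigl(H^1_S(\psi),\F_p\bigr)\]
is surjective.
\end{lem}
\begin{proof}
The degree $[F:k]$ is prime to $p$, so restriction to $G_F$ is injective on $H^1_S(\psi)$. Hence the image surjects onto each summand. The image is stable under $\Gal(F/k)$, which acts on the summands through distinct characters. So it is the direct sum of its projections.
\end{proof}

The next lemma is a special case of a result in \cite{MN90}.
\begin{lem}\label{lem:prat}
Let $k$ be totally real and $p$-rational, with $p$ unramified in $k$. Let $q\nmid p$ be a prime with $\kappa(\Frob_q)\not\equiv0\bmod p$. If $k'/k$ is cyclic of degree $p$ and ramified exactly at $q$, then $k'$ is totally real and $p$-rational.
\end{lem}
\begin{proof}
The field $k'$ is totally real since $p$ is odd. Let $\Omega$ be the maximal pro-$p$-extension of $k$ unramified outside $p$ and $q$, and $G=\Gal(\Omega/k)$. By Proposition~\ref{prop:PT}(4), $\Hom(G,\F_p)$ is spanned by $\kappa$ and a homomorphism cutting out $k'$. These two remain independent on a decomposition group at $q$. By Burnside's basis theorem this decomposition group equals $G$. So its inertia subgroup $I$ is normal in $G$, and $G/I$ is procyclic. A cyclic extension of $k'$ of degree $p$ unramified outside $p$ lies in $\Omega$ and is fixed by $I\cap\Gal(\Omega/k')$. The quotient of $\Gal(\Omega/k')$ by this subgroup is procyclic, so there is only one such extension.
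\end{proof}

For a number field $K$, let $\cC(K)$ be the space of continuous homomorphisms $x:G_K\to\Q_p$ such that $x_w\in\Q_p\kappa+\Q_pu_w$ for all $w\in P_K$. The hypothesis of the following lemma says that the logarithmic class group \cite{Jau94} of $K$ is trivial.

\begin{lem}\label{lem:X}
Suppose that $p$ is unramified in $K$ and $A^\emptyset(K,1)=\F_p\kappa$. Then $X_K$ is generated over $\Z_p$ by the Frobenius elements of the primes above $p$, and $\Gamma=\Gal(K_\infty/K)$ acts trivially on it. Moreover $\mu_p(K)=0$ and $\lambda_p(K)=\dim\cC(K)-1$.
\end{lem}
\begin{proof}
The primes above $p$ are totally ramified in $K_\infty/K$, so their Frobenius elements in $X_K$ are fixed by $\Gamma$. Let $D$ be the $\Z_p$-module they generate. Suppose $D\neq X_K$. By Nakayama's lemma, $X_K/D$ has a quotient of order $p$ with trivial $\Gamma$-action. The corresponding extension of $K_\infty$ has Galois group $\Gamma\times\Z/p\Z$ over $K$. So it is obtained by adjoining to $K_\infty$ the field cut out by some $x\in\Hom(G_K,\F_p)\setminus\F_p\kappa$. This $x$ is unramified outside $p$. The primes of $K_\infty$ above $p$ split in the extension, so $x_w\in\F_p\kappa$ for $w\mid p$. This contradicts the hypothesis. Hence $X_K=D$ and $\mu_p(K)=0$.

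It follows that the maximal unramified abelian pro-$p$-extension of $K_\infty$ is abelian over $K$, with group $X_K\times\Gamma$. A homomorphism $G_K\to\Q_p$ is unramified outside $p$. It factors through $X_K\times\Gamma$ exactly when it is a multiple of $\kappa$ on each inertia group above $p$, that is, when it lies in $\cC(K)$. This gives the rank.
\end{proof}

\section{Stability of Selmer groups}

We keep the notation $k,\eta,\Psi,F,S$ of Lemma~\ref{lem:indep}. Fix $\chi\in\Psi$, and for each $v\in S$ fix a cocycle $\theta_v$ of $G_v$ with values in $\chi$. A \emph{lifting datum} consists of
\begin{itemize}
\item a character $\psi\in\Psi$;
\item for each $v\in S$, a subspace $M_v\subset H^1(k_v,W(\theta_v,\psi))$ which is stable under all $G_v$-endomorphisms of $W(\theta_v,\psi)$; we let $M_v^+$ be its image in $H^1(k_v,\psi)$ and $M_v^-$ its preimage in $H^1(k_v,\chi\psi)$;
\item a subspace $A\subset H^1_S(\psi)$ such that $c_v\in M_v^+$ for all $c\in A$ and $v\in S$;
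\item a subspace $B\subset H^1_S((\chi\psi)^*)$ such that $b_v$ annihilates $M_v^-$ for all $b\in B$ and $v\in S$.
\end{itemize}
For example, if $\theta_v=0$, or if $\chi_v=1$ and $\psi_v\neq1$, we may take
\begin{equation}\label{eq:standard}
M_v=L_v^\Sigma(W(\theta_v,\psi)),\qquad\text{and then}\qquad M_v^+=L_v^\Sigma(\psi),\quad M_v^-=L_v^\Sigma(\chi\psi).
\end{equation}
Indeed $W(\theta_v,\psi)=\psi\oplus\chi\psi$ in the first case. In the second case all three spaces are zero, because $H^0(k_v,\psi)=0$.

Let $q\notin S$, and let $\theta$ be a cocycle of $G_{S+q}$ with values in $\chi$ such that $\theta|_{G_v}$ is cohomologous to $\theta_v$ for all $v\in S$. We regard $M_v$ as a subspace of $H^1(k_v,W(\theta,\psi))$; by stability this does not depend on the isomorphism used. We say that $c\in A$ \emph{lifts} if it is the image of a class in $H^1_{S+q}(W(\theta,\psi))$ which lies in $M_v$ for all $v\in S$.

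\begin{prop}\label{prop:lift}
Let finitely many lifting data be given, possibly none. Assume that the spaces $B$ belonging to the same $\psi$ are linearly independent. Then there are infinitely many primes $q\notin S$ for which there is a cocycle $\theta$ of $G_{S+q}$ with values in $\chi$ such that:

$(1)$ $\theta$ is ramified at $q$, and $\theta|_{G_v}$ is cohomologous to $\theta_v$ for all $v\in S$;

$(2)$ $\chi(\Frob_q)=\omega(\Frob_q)$ is a generator of $\chi(G_k)$, and $\kappa(\Frob_q)\not\equiv0\bmod p$;

$(3)$ for each datum, the classes in $A$ which lift form a space of dimension at most $\max(0,\dim A-\dim B)$.
\end{prop}

\begin{proof}
For each $\psi\in\Psi\cup\Psi\omega$ we choose cocycles representing the classes in $H^1(k,\psi)$, depending linearly on the class, and we identify classes with these cocycles. There are four steps.

\smallskip
\noindent\textbf{Step 1}: We attach a cochain $f_{c,b}$ to each datum and each pair $(c,b)\in A\times B$.

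We claim that $c\cup b\in H^2(k,\chi^*)$ is zero. By Proposition~\ref{prop:PT}(3) this can be checked locally. It is clear for $v\notin S$, where $c$ and $b$ are unramified. If $\chi_v\neq1$, then $H^2(k_v,\chi^*)=0$ by local duality. If $v\in S$ and $\chi_v=1$, then $(c,e)\mapsto(0,c)$ is an endomorphism of $W(\theta_v,\psi)$. So $M_v^+\subset M_v^-$, and $c_v\cup b_v=0$. This proves the claim.

Choose continuous cochains $f_{c,b}$ with values in $\chi^*$, bilinear in $(c,b)$, such that $df_{c,b}=c\cup b$. We enlarge $S$ so that they all factor through $G_S$. At each new place we put $\theta_v=0$ and take $M_v$ as in \eqref{eq:standard}, which is the space of unramified classes. A cocycle $\theta$ as in (1) for the larger set is unramified at the new places, and lifts for the original set are lifts for the larger set. So it suffices to prove the proposition for the larger set.

\smallskip
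\noindent\textbf{Step 2}: We define the local terms.

For $v\in S$ and $c\in A$, choose a cochain $e_v$ of $G_v$ such that $(c,e_v)$ is a cocycle of $W(\theta_v,\psi)$ with class in $M_v$. Then $e_v\cup b-\theta_v\cup f_{c,b}$ is a $2$-cocycle with values in $\omega$. Put
\[\Phi(c,b)=\sum_{v\in S}\inv_v\bigl(e_v\cup b-\theta_v\cup f_{c,b}\bigr).\]
Two choices of $e_v$ differ by a cocycle with class in $M_v^-$, which is annihilated by $b$. Hence $\Phi$ is a well-defined bilinear form on $A\times B$.

\smallskip
\noindent\textbf{Step 3}: We choose $q$ and $\theta$.

Take $\sigma\in G_k$ such that $\chi(\sigma)=\omega(\sigma)$ generates $\chi(G_k)$. For $\tau\in G_F$ and any of our $1$-cocycles $y$, we have $y(\tau\sigma)=y(\tau)+y(\sigma)$. By Lemma~\ref{lem:indep} we may therefore arrange that $\kappa(\sigma)\not\equiv0\bmod p$, that
\begin{equation}\label{eq:recip}
y(\sigma)=-\sum_{v\in S}\inv_v(\theta_v\cup y)\qquad\text{for all }y\in H^1_S(\chi^*),
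\end{equation}
and that $y(\sigma)=0$ for all $y\in H^1_S(\psi')$ with $\psi'\in\Psi\omega\setminus\{\chi^*\}$. Then for every datum
\begin{equation}\label{eq:bzero}
b(\sigma)=0\qquad\text{for all }b\in B.
\end{equation}
This is clear if $\psi\neq1$. If $\psi=1$, then $\theta_v$ is the image of $1\in H^0(k_v,\psi)$ under the connecting map. So $\theta_v\in M_v^-$, and \eqref{eq:bzero} follows from \eqref{eq:recip}.

Next we modify $\sigma$ by commutators. Write $f=f_{c,b}$. For $g,h\in G_F$ we have $f(gh)=f(g)+f(h)-c(g)b(h)$. All our $1$-cocycles vanish on $\gamma=ghg^{-1}h^{-1}$, and $gh=\gamma hg$. Hence
\[f(\gamma\sigma)-f(\sigma)=f(\gamma)=f(gh)-f(hg)=c(h)b(g)-c(g)b(h).\]
Fix $\psi\in\Psi$, and linear forms $\alpha$ on $H^1_S(\psi)$ and $\beta$ on $H^1_S((\chi\psi)^*)$. By Lemma~\ref{lem:indep}, there is an $h$ which induces $\alpha$ and is zero on the other summands. Likewise there is a $g$ which induces $\beta$ and is zero on the other summands. Replacing $\sigma$ by $\gamma\sigma$ preserves all the previous conditions. It adds $\alpha(c)\beta(b)$ to $f_{c,b}(\sigma)$ for the data belonging to $\psi$, and changes nothing for the other data. By repeating this we can add any bilinear form on $H^1_S(\psi)\times H^1_S((\chi\psi)^*)$. Since the spaces $B$ belonging to $\psi$ are independent, we can prescribe the forms $f_{c,b}(\sigma)$ for all data at once. We do this so that for each datum the form
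\begin{equation}\label{eq:pairing}
A\times B\longrightarrow\F_p,\qquad(c,b)\longmapsto\Phi(c,b)-f_{c,b}(\sigma)
\end{equation}
has rank $\min(\dim A,\dim B)$.

Let $E/k$ be a finite Galois extension containing $F$, through which the cochains $f_{c,b}$ and the groups $H^1_S(\psi')$, $\psi'\in\Psi\cup\Psi\omega$, factor. By Chebotarev's theorem there are infinitely many $q\notin S$, unramified in $E$, with $\Frob_q=\sigma$ on $E$ for a suitable choice of $G_q$. Such $q$ satisfy (2). The character $\chi^*$ is trivial on $G_q$. By Proposition~\ref{prop:PT}(4) there is a ramified class $\theta_q\in H^1(k_q,\chi)$ with
\begin{equation}\label{eq:normal}
\inv_q(\theta_q\cup y)=y(\Frob_q)\qquad\text{for all }y\in H^1_\ur(k_q,\chi^*).
\end{equation}
By \eqref{eq:recip} and \eqref{eq:normal}, the family $(\theta_v)_{v\in S+q}$ annihilates $H^1_S(\chi^*)$. By Proposition~\ref{prop:PT}(2), there is a cocycle $\theta$ of $G_{S+q}$ which has the class of $\theta_v$ at each $v\in S$, and the class of $\theta_q$ modulo $H^1_\ur$ at $q$. This proves (1).

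\smallskip
\noindent\textbf{Step 4}: We prove (3).

Suppose that $c\in A$ lifts, and represent a lift by a cocycle $(c,e)$ of $G_{S+q}$. Let $b\in B$ and $f=f_{c,b}$. Then $Z=e\cup b-\theta\cup f$ is a $2$-cocycle of $G_{S+q}$ with values in $\omega$. Its invariants outside $S+q$ are zero. For $v\in S$ write $\theta|_{G_v}=\theta_v+da$. On $G_v$ we have
\[Z=(e+ac)\cup b-\theta_v\cup f-d(af),\]
and $e+ac$ is an allowed choice of $e_v$. So $\sum_{v\in S}\inv_v Z=\Phi(c,b)$. By \eqref{eq:bzero} the cocycle $b$ vanishes identically on $G_q$. Hence $f|_{G_q}$ is an unramified cocycle, and $\inv_qZ=-f(\sigma)$ by \eqref{eq:normal}. The invariants of $Z$ sum to zero, so $c$ lies in the left kernel of \eqref{eq:pairing}.
\end{proof}

We apply this first with $\chi=1$. It gives a tower in which the degree grows exponentially, while the Selmer groups we care about grow at most linearly. Below, exponents $j$ of $\eta$ are taken in $\Z/(p-1)\Z$, where parity makes sense.

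\begin{prop}\label{prop:base}
Let $r\geq1$. There exist a totally real field $k$ of $p$-power degree $n$, a character $\eta$ of $G_k$, and positive integers $R$ and $t$ with
\begin{equation}\label{eq:room}
R-r\geq t,\qquad n-3R\geq3t,
\end{equation}
such that:

$(1)$ $k$ is $p$-rational and $p$ is unramified in $k$.

$(2)$ $P_k$ consists of $n-R$ primes $v$ with $\eta_v=1$, and of $r$ primes $v$ at which $\eta_v$ is unramified of order $p-1$. There are exactly $2R$ real places with $\eta_v\neq1$.

$(3)$ $\dim A^\emptyset(k,\eta^j)\leq t$ for all $j$, $\dim A^P(k,\eta^j)\leq t$ for even $j\neq0$, and $\dim B^P(k,\eta^j)\leq t$ for odd $j$.
\end{prop}

\begin{proof}
The field $\Q$ is $p$-rational. Apply Proposition~\ref{prop:lift} repeatedly with $\eta=\chi=1$, with all $\theta_v=0$ and with no lifting data. By Lemma~\ref{lem:prat} we obtain totally real $p$-rational fields of arbitrarily large $p$-power degree in which $p$ splits completely. Let $k^{(0)}$ be one of them, of degree $n_0>3r$.

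Call $r$ of its primes above $p$ \emph{special}. By the Grunwald--Wang theorem \cite[Chapter X]{AT}, there is a character $\eta$ of $k^{(0)}$ which is unramified of order $p-1$ at the special primes, trivial at the other primes above $p$, and nontrivial at exactly $2r$ real places. No condition is imposed above $2$, so the exceptional case of that theorem does not interfere. For even $j\neq0$ let $\Sigma_j=P$. For odd $j$ let $\Sigma_j$ be a set of $n_0-2r$ non-special primes above $p$. In an extension of $k^{(0)}$, we use the same names for the primes lying above these.

We construct a tower of totally real $p$-rational fields $k^{(m)}$. Each step will be cyclic of degree $p$, with the special primes inert and the other primes above $p$ split. Then $k^{(m)}$ satisfies (1) and (2) with $n=n_0p^m$ and $R=rp^m$, and \eqref{eq:GW} gives
\begin{equation}\label{eq:balanced}
\dim A^{\Sigma_j}(k^{(m)},\eta^j)-\dim B^{\Sigma_j}(k^{(m)},\eta^j)=\begin{cases}-R&\text{if $j\neq0$ is even},\\0&\text{if $j$ is odd}.\end{cases}
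\end{equation}

Suppose $k^{(m)}$ has been constructed. Let $S$ consist of its infinite places, its primes above $p$, and the primes where $\eta$ ramifies. Take $\chi=1$. Put $\theta_v=u_v$ at the special primes and $\theta_v=0$ at the other places of $S$. For each $j\neq0$ we take the lifting datum with $\psi=\eta^j$, with $M_v$ given by \eqref{eq:standard} for $\Sigma=\Sigma_j$, and with
\[A=A^{\Sigma_j}(k^{(m)},\psi),\qquad B=B^{\Sigma_j}(k^{(m)},\psi).\]
This is allowed because $\psi_v\neq1$ at the special primes. Let $q$ and $\theta$ be given by Proposition~\ref{prop:lift}, and put $k^{(m+1)}=(k^{(m)})_\theta$. It has the required splitting above $p$, and it is totally real and $p$-rational by Lemma~\ref{lem:prat}. By \eqref{eq:balanced}, no nonzero class in $A$ lifts.

\vskip0.2cm
\noindent\textbf{Claim}: $\dim A^{\Sigma_j}(k^{(m+1)},\psi)\leq\dim A+p$.
\vskip0.2cm

Consider the cocycles $G_{S+q}\to V_i\otimes\psi$ which represent elements of $A^{\Sigma_j}(k^{(m+1)},\psi)$, and let $C_i\subset H^1_{S+q}(\psi)$ be the space of their leading classes. The dimension in the claim is at most $\sum_{i=0}^{p-1}\dim C_i$. The subspace $C_i\cap H^1_S(\psi)$ has codimension at most $1$ in $C_i$, and it is contained in $A$ by Lemma~\ref{lem:local}. For $i\geq1$ its elements lift, by \eqref{eq:graded} and Lemma~\ref{lem:local}, so it is zero. Thus $\dim C_0\leq\dim A+1$ and $\dim C_i\leq1$ for $i\geq1$. The claim follows.

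Hence there is an integer $t_0\geq1$ such that $\dim A^{\Sigma_j}(k^{(m)},\eta^j)\leq t_0+pm$ for all $m$ and all $j\neq0$. Put $k=k^{(m)}$ and $t=t_0+pm$, with $m$ so large that \eqref{eq:room} holds. Now (3) follows from \eqref{eq:balanced}, the inclusions $A^\emptyset\subset A^{\Sigma_j}$ and $B^P\subset B^{\Sigma_j}$, and the equality $A^\emptyset(k,1)=\F_p\kappa$.
\end{proof}

\section{The case that $p$ is odd}

In this section $r\geq1$, and $k,\eta,n,R,t$ are as in Proposition~\ref{prop:base}. By \eqref{eq:GW},
\begin{equation}\label{eq:table}
\dim A^P(k,\eta^j)-\dim B^P(k,\eta^j)=\begin{cases}1+r-R&\text{if }j=0,\\-R&\text{if $j\neq0$ is even},\\R&\text{if $j$ is odd},\end{cases}
\end{equation}
and
\begin{equation}\label{eq:big}
\dim B^\emptyset(k,\eta^j)\geq n-2R\qquad\text{for all }j.
\end{equation}

\subsection{Construction of the field $K$}
Let $Q$ be a finite set of primes which split completely in $F$. For each $v\in Q$ choose a ramified homomorphism $\theta_v:G_v\to\F_p$; one exists because $\omega_v=1$. Let $A_j$ and $B_j$ be the Selmer group and the dual Selmer group for $\eta^j$ obtained from the conditions $L_v^P(\eta^j)$ on replacing the unramified line by $\F_p\theta_v$ at each $v\in Q$. By Proposition~\ref{prop:PT}(1), $\dim A_j-\dim B_j$ is still given by \eqref{eq:table}.

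\begin{lem}\label{lem:twist}
One can choose $Q$ with $|Q|=t$ such that:

$(1)$ If $x\in\Hom(G_k,\F_p)$ is unramified outside $P\cup Q$ and $x_v\in U_v^P$ for all $v\in P$, then $x\in\F_p\kappa$.

$(2)$ $A_0=\F_p\kappa$ and $\dim B_0=R-r$.

$(3)$ For even $j\neq0$, $A_j=0$ and $\dim B_j=R$. For odd $j$, $\dim A_j=R$ and $B_j=0$.
\end{lem}
\begin{proof}
We add primes to $Q$ one at a time. Statement (1) holds for $Q=\emptyset$ since $k$ is $p$-rational. Suppose it holds for a set $Q$ with $|Q|<t$. The homomorphisms in (1) form a Selmer group. Its dual Selmer group $\widetilde B\subset H^1(k,\omega)$ has dimension $R-r-|Q|>0$, by Proposition~\ref{prop:PT}(1) and \eqref{eq:room}. By Lemma~\ref{lem:indep} and Chebotarev's theorem, there is a prime $v\notin Q$, completely split in $F$, such that evaluation at $\Frob_v$ is
\begin{itemize}
\item zero on $\kappa\bmod p$ and nonzero on $\widetilde B$;
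\item nonzero on each of the spaces $A_j$ and $B_j$, $j\neq0$, which is not zero.
\end{itemize}
Indeed these conditions concern distinct summands in Lemma~\ref{lem:indep}. By Proposition~\ref{prop:PT}(2) and (4), allowing ramification at $v$ does not enlarge a Selmer group whose dual Selmer group is nonzero at $\Frob_v$. Hence (1) holds for $Q\cup\{v\}$.

Let $j\neq0$ be even. Then $B_j\neq0$ by \eqref{eq:table}, so for the same reason the new $A_j$ consists of classes unramified at $v$. It is therefore $\{c\in A_j:c(\Frob_v)=0\}$, and its dimension drops by one unless it was zero. For odd $j$ we have $A_j\neq0$, and the line $(\F_p\theta_v)^\perp$ contains no nonzero unramified class. So the same argument applies to $B_j$.

By Proposition~\ref{prop:base}(3), all these spaces vanish after $t$ steps. Since $\kappa\bmod p$ is trivial on $G_v$ for $v\in Q$, statement (1) gives $A_0=\F_p\kappa$. The remaining dimensions follow from \eqref{eq:table}.
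\end{proof}

Fix such a set $Q$. Let $S$ consist of the infinite places, $P$, $Q$ and the primes where $\eta$ ramifies. We shall apply Proposition~\ref{prop:lift} with $\chi=\eta$, with the chosen $\theta_v$ for $v\in Q$, and with $\theta_v=0$ for $v\in S\setminus Q$.

Let $\zeta$ be a primitive $p$-th root of unity and $\co=\Z_p[\zeta]$. Let $\varpi$ be the uniformizer of $\co$ with $\varpi^{p-1}=-p$ and $\zeta\equiv1+\varpi\bmod\varpi^2$. For $v\in Q$, let $G_v$ act on $\co$ through $\zeta^{\theta_v}$. The basis $1,\varpi$ identifies $\co/\varpi^2$ with $W(\theta_v,\eta^j)$ for every $j$, and the $G_v$-endomorphisms of this module are the multiplications by elements of $\co$. Let $\xi_v$ be the class of the cocycle $g\mapsto(\zeta^{\theta_v(g)}-1)/\varpi$ in $H^1(k_v,\co)$, and let $\bar\xi_v$ be its reduction modulo $\varpi^2$. It is killed by $\varpi$, and it reduces to $\theta_v$ modulo $\varpi$.

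We use two families of lifting data, each with one datum for every $\psi=\eta^j$.

\smallskip
\noindent\textbf{Family I.} For $v\in S\setminus Q$ let $M_v=L_v^P(W(\theta_v,\eta^j))$. For $v\in Q$ let $M_v=\F_p\bar\xi_v$. In the latter case $M_v$ maps isomorphically onto $M_v^+=\F_p\theta_v$. So $M_v^-$ is the image of the connecting map, which is also $\F_p\theta_v$. Hence we may take $A=A_j$ and $B=B_{j+1}$.

\smallskip
\noindent\textbf{Family II.} For $v\in S\setminus Q$ let $M_v=L_v^\emptyset(W(\theta_v,\eta^j))$. For $v\in Q$ let $M_v=H^1(k_v,W(\theta_v,\eta^j))$. Let $A=A'_j$ be the space of all classes in $H^1_S(\eta^j)$ which lie in $M_v^+$ for every $v\in S$. Then
\[\dim A_j'\leq\dim A^\emptyset(k,\eta^j)+|Q|\leq2t.\]
By \eqref{eq:big}, the classes in $B^\emptyset(k,\eta^{j+1})$ which are trivial at all $v\in Q$ form a space of dimension at least $n-2R-t$. Since $\dim B_{j+1}\leq R$, this space has a subspace $B'_{j+1}$ with
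\[B'_{j+1}\cap B_{j+1}=0,\qquad\dim B'_{j+1}\geq n-3R-t\geq2t.\]
We take $B=B'_{j+1}$.

\smallskip
The hypothesis of Proposition~\ref{prop:lift} holds for the union of the two families. Let $q$ and $\theta$ be given by it, and put
\[K=k_\theta.\]
The extension $K/k$ is ramified at $q$, and $p$ is unramified in $K$. By Proposition~\ref{prop:lift}(3) and Lemma~\ref{lem:twist} we have:
\begin{enumerate}
\item[(I)] For odd $j\neq-1$, no nonzero class in $A_j$ lifts in Family I. The classes in $A_{-1}$ which lift form a space of dimension at most $r$.
\item[(II)] For all $j$, no nonzero class in $A'_j$ lifts in Family II.
\end{enumerate}
Moreover $\eta(\Frob_q)=\omega(\Frob_q)$ generates $\F_p^\times$. So Proposition~\ref{prop:PT}(4) gives
\begin{equation}\label{eq:atq}
H^1_{S+q}(\eta^j)=H^1_S(\eta^j)\quad\text{for }j\neq1,\qquad H^1_{S+q}(\eta)=H^1_S(\eta)\oplus\F_p\theta.
\end{equation}

\subsection{Generation by the primes above $p$}

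\begin{prop}\label{prop:gen}
We have $A^\emptyset(K,1)=\F_p\kappa$.
\end{prop}
\begin{proof}
Represent a given element of $A^\emptyset(K,1)$ by a cocycle $x:G_{S+q}\to V_i$ with $i\geq0$ as small as possible. Let $c\in H^1_{S+q}(\eta^{-i})$ be its leading class. If $i\neq p-2$, then $c$ is unramified at $q$ by \eqref{eq:atq}. The coboundary of $z^{p-1}$ has values in $V_{p-2}$ and leading class $\theta$. So for $i=p-2$ we may subtract a multiple of it from $x$, and again assume that $c$ is unramified at $q$.

Suppose $i\geq1$. By \eqref{eq:graded}, $x$ modulo $V_{i-2}$ is a cocycle of $W(\theta,\eta^{-i})$. By Lemma~\ref{lem:local} it satisfies the conditions $M_v$ of Family II for $v\in S\setminus Q$, and there is no condition for $v\in Q$. Thus $c\in A'_{-i}$ and $c$ lifts. By (II) we get $c=0$, which contradicts the minimality of $i$.

Hence $i=0$, and our element is the restriction to $G_K$ of $c\in H^1_S(1)$. By Lemma~\ref{lem:local}, $c_v\in U_v^\emptyset$ for all finite $v\in S\setminus Q$. So $c\in\F_p\kappa$ by Lemma~\ref{lem:twist}(1).
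\end{proof}

\subsection{The rank of $X_K$}
In view of Lemma~\ref{lem:X}, it remains to compute $\dim\cC(K)$. Note that $\cC(k)=\Q_p\kappa$, since $k$ is $p$-rational.

\begin{prop}\label{prop:lower}
We have $\dim\cC(K)\geq r+1$.
\end{prop}
\begin{proof}
Let $E_K$ be the unit group of $K$, and consider
\[\rho_K:E_K\otimes\Q_p\longrightarrow\Q_p^{P_K},\qquad\varepsilon\longmapsto\bigl(\log_p\mathbf N_{K_w/\Q_p}\varepsilon\bigr)_w.\]
By class field theory, $\Hom(G_K,\Q_p)$ is the space of continuous homomorphisms $\prod_{w\mid p}\co_{K_w}^\times\to\Q_p$ which vanish on $E_K$. The $w$-component of $\kappa$ is a nonzero multiple of $\log_p\circ\,\mathbf N_{K_w/\Q_p}$. Hence $\cC(K)$ is dual to $\coker\rho_K$, and the same holds for $k$.

The inclusion $k\subset K$ and the norm map exhibit $\rho_k$ as a direct summand of $\rho_K$. On the targets these maps are $(a_v)\mapsto([K_w:k_v]a_v)_w$ and summation over $w\mid v$, and on both source and target their composite is multiplication by $p$. Counting dimensions in the complementary summand, we get
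\[\dim\cC(K)\geq1+\bigl(|P_K|-|P_k|\bigr)-\bigl(\rank E_K-\rank E_k\bigr).\]

The places of $K$ above $v$ correspond to the orbits of $G_v$ on $\F_p$. If $v$ is above $p$ or infinite, then $G_v$ fixes a point and acts around it through $\eta_v$. So there are $p$ orbits if $\eta_v=1$. There are $2$ orbits if $\eta_v$ has order $p-1$, and $(p+1)/2$ orbits if $\eta_v$ has order $2$. By Proposition~\ref{prop:base}(2),
\begin{align*}
|P_K|-|P_k|&=(p-1)(n-R)+r,\\
\rank E_K-\rank E_k&=(p-1)(n-2R)+\tfrac{p-1}{2}\cdot2R=(p-1)(n-R).\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{prop:upper}
We have $\dim\cC(K)\leq r+1$.
\end{prop}
\begin{proof}
For $a\in\F_p^\times$, let $[a]\in\Z_p^\times$ be its Teichm\"uller lift, and let $s_a$ be the automorphism of $\co$ with $s_a(\zeta)=\zeta^a$. Then $s_a(\varpi)=[a]\varpi$. Let $T_j$ be $\co$ with the action
\[g\cdot y=[\eta(g)]^j\,\zeta^{\theta(g)}\,s_{\eta(g)}(y)\]
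of $G_{S+q}$. Then $T_j/\varpi^2T_j\cong W(\theta,\eta^j)$, and there is an exact sequence
\begin{equation}\label{eq:Tj}
0\longrightarrow T_{j+1}\xrightarrow{\ \varpi\ }T_j\longrightarrow\eta^j\longrightarrow0.
\end{equation}
Let $\cH_j$ be the finitely generated $\Z_p$-module of classes in $H^1_{S+q}(T_j)$ whose image in $H^1(k_v,T_j\otimes\Q_p)$ lies in $(\Q_p\kappa+\Q_pu_v)\otimes(T_j\otimes\Q_p)^{G_v}$ for all $v\in P$. Let $C_j$ be the image of $\cH_j$ in $H^1_{S+q}(\eta^j)$.

\smallskip
\noindent\textbf{Step 1}: We show that $\dim\cC(K)=\sum_j\dim C_j$.

The permutation representation of $G_k$ on the set $\F_p$ over $\Q_p$ is $\Q_p\oplus(T_0\otimes\Q_p)$; the second projection sends the point $z$ to $\zeta^z$. Shapiro's lemma respects the conditions at $p$, as in the proof of Lemma~\ref{lem:local}(a). Therefore
\[\dim\cC(K)=\dim\cC(k)+\rank\cH_0=1+\rank\cH_0.\]
The conditions defining $\cH_j$ depend only on $T_j\otimes\Q_p$, and $H^0(k,T_j)=0$. So \eqref{eq:Tj} gives exact sequences
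\[0\longrightarrow H^0(k,\eta^j)\longrightarrow\cH_{j+1}\xrightarrow{\ \varpi\ }\cH_j\longrightarrow C_j\longrightarrow0.\]
The composite of these $p-1$ maps $\varpi$ is multiplication by $-p$ on $\cH_0$. The quantity $|\coker|/|\ker|$ is multiplicative under composition, and for $-p$ it equals $p^{\rank\cH_0}$. Hence $\rank\cH_0=\sum_j\dim C_j-1$.

\smallskip
\noindent\textbf{Step 2}: We show that for $x\in\cH_j$, the reduction of $x$ modulo $\varpi^2$ satisfies the conditions $M_v$ of Family I for all $v\in S$.

We use two standard facts about a lattice $T$ on which $G_v$ acts through a finite group, with $T^{G_v}=0$. First, the torsion subgroup of $H^1(k_v,T)$ is $H^0(k_v,T\otimes\Q_p/\Z_p)$. Second, if $v\nmid p$, then $H^1(k_v,T)$ is torsion, by local duality and the local Euler characteristic formula.

Let $v\in Q$. Then $H^1(k_v,T_j)\cong\varpi^{-1}\co/\co$ is generated by $\xi_v$, as required.

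Let $v\in S\setminus Q$ be finite. Then $G_v$ acts on $T_j$ through a group of order prime to $p$. So $T_j=T_j^{G_v}\oplus T'$, where $H^0(k_v,T'\otimes\Q_p/\Z_p)=0$. Thus $H^1(k_v,T')$ is torsion-free, and it is zero if $v\nmid p$. For $v\nmid p$ we have $\Hom(G_v,\Z_p)=\Z_pu_v$, so $x_v\in u_v\otimes T_j^{G_v}$. For $v\in P$, the homomorphisms $\kappa$ and $u_v$ are independent modulo $p$, so the definition of $\cH_j$ gives $x_v\in(\Z_p\kappa+\Z_pu_v)\otimes T_j^{G_v}$. In both cases the reduction of $x_v$ lies in $L_v^P(T_j/\varpi^2T_j)$.

\smallskip
\noindent\textbf{Step 3}: We bound $\sum_j\dim C_j$.

Put $C'_j=C_j\cap H^1_S(\eta^j)$. By \eqref{eq:atq}, $C'_j=C_j$ for $j\neq1$, and $C'_1$ has codimension at most $1$ in $C_1$. By Step 2, $C'_j$ is contained in $A_j$ and its elements lift in Family I.

For even $j\neq0$ we get $C'_j=0$ by Lemma~\ref{lem:twist}(3). For $j=0$ we have $C'_0\subset\F_p\kappa$. If $\kappa$ lifted, then $\theta\cup\kappa$ would be a coboundary. But at $q$ the class $\theta$ is ramified, $\kappa$ is unramified and nonzero, and $\eta_q=\omega_q$. So $\theta\cup\kappa$ is nonzero at $q$ by Proposition~\ref{prop:PT}(4). Hence $C'_0=0$. For odd $j$, statement (I) gives $C'_j=0$ if $j\neq-1$, and $\dim C'_{-1}\leq r$. Altogether $\sum_j\dim C_j\leq r+1$.
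\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
By Proposition~\ref{prop:gen}, Lemma~\ref{lem:X} applies to $K$. The primes above $p$ are totally ramified in $K_\infty/K$, so $X_K$ surjects onto the $p$-class group of each $K_n$. This proves (1). By Propositions~\ref{prop:lower} and \ref{prop:upper}, the finitely generated $\Z_p$-module $X_K$ has rank $r$, which proves (2). There are infinitely many choices of $q$, and $K/k$ is ramified at $q$. So we obtain infinitely many fields $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $p$ odd]
For $r\geq1$ this follows from Theorem~\ref{thm:odd}. For $r=0$, apply Lemma~\ref{lem:X} to the infinitely many totally real $p$-rational fields obtained at the beginning of the proof of Proposition~\ref{prop:base}.
\end{proof}

\section{The case $p=2$}
This case is known, and we include it for completeness.

\begin{proof}[Proof of Theorem~\ref{thm:main} for $p=2$]
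Let $m>3$ be odd and squarefree, and $K=\Q(\sqrt{-m})$. Ferrero \cite{Fer80} and Kida \cite{Kid79} proved that $\mu_2(K)=0$ and
\[\lambda_2(K)=-1+\sum_{\ell\mid m}2^{v_2(\ell^2-1)-3},\]
where $\ell$ runs over the prime factors of $m$. Take for $m$ any product of $r+1$ distinct primes congruent to $5$ modulo $8$.
\end{proof}

\end{document}
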